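\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\E{\mathbb{E}}
\newcommand\Pb{\mathbb{P}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cH{\mathcal{H}}
\newcommand\cV{\mathcal{V}}
\newcommand\cX{\mathcal{X}}
\newcommand\cY{\mathcal{Y}}
\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{rmrk}[thrm]{Remark}
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{prpstn}[thrm]{Proposition}

\begin{document}
\title{\bf Exponential Mixing of the Korteweg-de Vries Equation with Localized Damping and Localized White Noise on a Periodic Domain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Laurent, Rosier and Zhang \cite{LRZ} proved that a feedback acting on an arbitrary subdomain of the circle $\T$ brings every solution of the Korteweg-de Vries equation to a constant state. This paper studies localized damping in the presence of a random force that is white in time. We show that the equation has a {\em unique} invariant measure, which attracts the law of every $H^2$ solution at an {\em exponential} rate. The damping may be {\em arbitrarily weak} and supported in an {\em arbitrarily small} interval. The noise may be a {\em single} Brownian motion, acting through a fixed profile with arbitrarily small support. Even for a constant damping and many forced modes, exponential mixing under white noise was previously known only when the damping is large. The proof combines a Lyapunov functional with Gaussian-type tails, propagation of compactness, and the control of the linearized system along Brownian trajectories.
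\end{abstract}

\section{Introduction}

The Korteweg-de Vries (KdV) equation
\begin{equation}\label{kdv}
u_t+uu_x+u_{xxx}=0
\end{equation}
describes long waves of small amplitude that travel in one direction through a dispersive medium. Here $u$ is real and $x\in\T=\R/2\pi\Z$. We write $\|\cdot\|_s$ for the norm of $H^s(\T)$, $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and the scalar product of $L^2(\T)$, and $[u]$ for the mean value of $u$. A subscript $0$, as in $H^s_0(\T)$, indicates mean value zero. Smooth solutions of \eqref{kdv} conserve infinitely many integrals, among them $\|u\|^2$ and
\begin{equation}\label{integrals}
\int_\T\Big(u_x^2-\frac13u^3\Big)dx,\qquad
I(u)=\int_\T\Big(u_{xx}^2-\frac53uu_x^2+\frac5{36}u^4\Big)dx .
\end{equation}
The free equation therefore never forgets its initial state.

An action on a small part of $\T$ changes this. Let $g\ge0$ be a smooth function with $\int_\T g=1$, and set $Gh=g\,(h-\int_\T gh)$. The following result of Laurent, Rosier and Zhang \cite{LRZ} extends to large data a theorem of Russell and Zhang \cite{RZ}.

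\bigskip
\noindent{\bf Theorem A:} {\em Fix $s\ge0$ and the mean value $[u_0]$. There are $\kappa>0$ and a nondecreasing function $\alpha$ such that the solutions of $u_t+uu_x+u_{xxx}=-GG^*u$ obey
\[
\|u(t)-[u_0]\|_s\le\alpha(\|u_0-[u_0]\|)\,e^{-\kappa t}\,\|u_0-[u_0]\|_s .
\]}

\noindent
On a bounded interval, results of the same kind hold for the pointwise feedback $-a(x)u$ \cite{PMVZ,Pazoto}.

A damped system that is also excited by noise does not come to rest, and stability has to be understood in a statistical sense. We consider
\begin{equation}\label{sys}
u_t+uu_x+u_{xxx}+a(x)u=\sum_{j=1}^m\sigma_j(x)\,\dot\beta_j(t),\qquad u(0)=u_0,
\end{equation}
where $a,\sigma_1,\dots,\sigma_m\in C^\infty(\T)$, $a\ge0$, $a\not\equiv0$, and the $\beta_j$ are independent standard Brownian motions. It defines a Markov process on $H^2(\T)$. If $a$ is constant and $[\sigma_j]=0$ for all $j$, it also defines one on $H^2_0(\T)$.

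\medskip
\noindent{\bf Mixing problem:} {\em Does the law of $u(t)$ converge exponentially fast to a measure that does not depend on $u_0$?}

\medskip
To be precise, let $\cX$ be one of these two phase spaces. We say that \eqref{sys} is {\em exponentially mixing in $\cX$} if it has exactly one invariant probability measure $\mu$ on $\cX$, and if for each $s\in[0,2)$ there are $C,\kappa>0$ such that
\begin{equation}\label{mix}
\Big|\E f(u(t))-\int_\cX f\,d\mu\Big|\le C\,(1+\|u_0\|_2)\,e^{-\kappa t}
\end{equation}
for all $t\ge0$, all $u_0\in\cX$, and all $f:\cX\to[-1,1]$ with $|f(u)-f(u')|\le\|u-u'\|_s$.

For parabolic equations there is a well developed theory, which covers degenerate and localized noises \cite{HM06,HM08,Shi,KNS}. For dispersive equations much less is known. Debussche and Odasso \cite{DO} obtained polynomial mixing for a damped Schr\"odinger equation with white noise. The two results closest to ours are due to Glatt-Holtz, Martinez and Richards \cite{GMR} and to Chen, Xiang, Zhang and Zhao \cite{CXZZ}. We recall them in outline.

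\bigskip
\noindent{\bf Theorem B} \cite{GMR}{\bf :} {\em Let $a>0$ be constant and let the noise be white in time. The invariant measure on $H^2_0(\T)$ is unique if sufficiently many Fourier modes are forced. Exponential mixing holds if $a$ is sufficiently large.}

\bigskip
\noindent{\bf Theorem C} \cite{CXZZ}{\bf :} {\em Let $a>0$ be constant, and replace the white noise by a bounded random force, localized in space and time, which excites sufficiently many modes. Then exponential mixing holds in $L^2_0(\T)$.}

\bigskip
These results leave three questions. The first is stated as an open problem in \cite[Section 1.3]{CXZZ}.

\medskip
\noindent{\bf Question 1:} {\em Does exponential mixing hold under white noise when the damping is small?}

\medskip
\noindent{\bf Question 2:} {\em Can the number of noises be independent of the damping and of the amplitude of the force? Is one enough?}

\medskip
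\noindent{\bf Question 3:} {\em Can the damping be confined to a small subdomain, as it is in Theorem A?}

\medskip
The main result of this paper answers all three at once.

\begin{thrm}\label{main1}
Let $\omega\subset\T$ be a nonempty open set. There exists $\sigma\in C_0^\infty(\omega)$ such that, for every nonnegative $a\in C^\infty(\T)$ with $a\not\equiv0$ and every $\nu\ne0$, the system
\[
u_t+uu_x+u_{xxx}+a(x)u=\nu\,\sigma(x)\,\dot\beta(t)
\]
is exponentially mixing in $H^2(\T)$.
\end{thrm}

For the mean-zero phase space of Theorem B, two Fourier modes suffice.

\begin{thrm}\label{main2}
Let $a$ be any positive constant. Assume that $[\sigma_j]=0$ for all $j$, and that the span of the $\sigma_j$ contains $\cos x$ and $\sin x$. Then \eqref{sys} is exponentially mixing in $H_0^2(\T)$.
\end{thrm}

Both theorems are instances of one criterion. Let $\cV$ be the smallest vector space that contains $\sigma_1,\dots,\sigma_m$ and is stable under the maps $f\mapsto(\sigma_jf)_x$.

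\begin{thrm}\label{main3}
Assume that one of the following holds for some nonempty open interval $\omega_0\subset\T$.
\begin{itemize}
\item[(A)] $\cX=H^2(\T)$, and every $\varphi\in L^2(\T)$ orthogonal to $\cV$ vanishes on $\omega_0$.
\item[(B)] $\cX=H^2_0(\T)$, $a$ is constant, $[\sigma_j]=0$ for all $j$, and every $\varphi\in L^2(\T)$ orthogonal to $\cV$ is constant on $\omega_0$.
\end{itemize}
Then \eqref{sys} is exponentially mixing in $\cX$.
\end{thrm}

\begin{rmrk}\quad
\begin{itemize}
\item[(i)] No relation is imposed between the sizes of the damping and of the noise, and their supports may be disjoint.
\item[(ii)] The constants in \eqref{mix} come from a compactness argument and are not explicit.
\item[(iii)] We do not treat initial data that are merely in $L^2(\T)$, an additional deterministic force, or the mass-conserving damping $GG^*$ of Theorem A.
\end{itemize}
\end{rmrk}

The proof has three parts. First, white noise drives the solution to arbitrarily large states, so a decay estimate whose constant depends on the size of the data is of no use. We correct the conserved integrals by multipliers of Kato's type \cite{Kato}, in such a way that large solutions feel the damping $a(x)$ as if it were the constant $[a]$. This yields exponential moments for $\int_0^t\|u_x\|_{L^\infty}$, the quantity that governs the separation of two solutions. The use of the conserved integrals to obtain exponential moments comes from \cite{GMR}, where $a$ is constant.

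Second, we stabilize the linearized system along a trajectory. Its high frequencies decay at the rate $[a]$, by a propagation of compactness argument modelled on \cite{LRZ}. Its low frequencies are approximately controllable through the profiles $\sigma_j$, because Brownian paths are rough. This splitting is the one used for bounded noises in \cite{LWXZZ,CXZZ}, and the use of quadratic variation goes back to Mattingly and Pardoux \cite{MP}.

Third, the control is turned into a coupling, following the idea of Shirikyan \cite{Shi}. Our control is not adapted and is available only for most paths of the noise. We implement it by a random choice among finitely many deterministic shifts of the Wiener measure, and we do nothing on the remaining paths. The loss on those paths is affordable when distances are measured by a small power of the $L^2$ norm. The weighted distances and the concluding argument follow \cite{HM08,HMS,BKS}.

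\medskip
The sections are arranged as follows.

\smallskip
- Section 2 deals with the control and stabilization of the linearized systems.

\smallskip
- Section 3 contains the Lyapunov functional and the a priori estimates.

\smallskip
- Section 4 is devoted to the proof of Theorem \ref{main3}.

\smallskip
- Section 5 constructs the profile $\sigma$ and proves Theorems \ref{main1} and \ref{main2}.

\medskip
In Sections 2--4 we assume (A) or (B). We set $\bar a=[a]>0$, and we let $\cY$ be $L^2(\T)$ in case (A) and $L^2_0(\T)$ in case (B).

\section{Linear Systems}

Fix $T,M>0$. Let $\cB_M$ be the set of $b\in C([0,T];L^2(\T))$ with $\sup_t\|b(t)\|_2\le M$, endowed with the distance of $C([0,T];L^2(\T))$. By interpolation, $b$ and $b_x$ are continuous on $\T\times[0,T]$, and convergence in $\cB_M$ implies the uniform convergence of both. For $b\in\cB_M$ consider the system
\begin{equation}\label{lin}
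w_t+w_{xxx}+(bw)_x+aw=F,\qquad w(0)=w_0,
\end{equation}
and its adjoint
\begin{equation}\label{adj}
\varphi_t+\varphi_{xxx}+b\varphi_x-a\varphi=0 .
\end{equation}

The energy method and Friedrichs' lemma give the following standard facts. For $k\in\{0,1\}$, $w_0\in H^k$ and $F\in L^1(0,T;H^k)$, system \eqref{lin} has a solution in $C([0,T];L^2)\cap L^\infty(0,T;H^k)$, with bounds that are uniform for $b\in\cB_M$. It is unique among distributional solutions in $L^\infty(0,T;L^2)$, and
\begin{equation}\label{energy}
\frac d{dt}\|w\|^2=-\int_\T(b_x+2a)w^2\,dx+2(F,w).
\end{equation}
Likewise, \eqref{adj} has a unique solution in $C([0,T];L^2)$ for each final datum in $L^2$. It satisfies
\begin{equation}\label{dual}
\frac d{dt}(\varphi,\psi)=\big(\varphi,\ \psi_t+\psi_{xxx}+(b\psi)_x+a\psi\big)
\end{equation}
whenever $\psi$ is regular or is a solution of \eqref{lin}.

Let $\cC$ be the space of continuous paths $\xi:[0,T]\to\R^m$ with $\xi(0)=0$, with the supremum norm $|\cdot|_\infty$. Let $\cH\subset\cC$ be the Cameron-Martin space, normed by $\|\dot h\|_{L^2(0,T)}$. When $w_0\in\cY$ and $F=\sum_j\dot h_j\sigma_j$ with $h\in\cH$, we write the final state of \eqref{lin} as
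\[
w(T)=J_bw_0+A_bh\in\cY .
\]
Call $\xi\in\cC$ {\em rough} if, along the dyadic partitions $t_k=k2^{-n}T$,
\[
\lim_{n\to\infty}\sum_{t_{k+1}\le t}\big(\xi_i(t_{k+1})-\xi_i(t_k)\big)\big(\xi_j(t_{k+1})-\xi_j(t_k)\big)=\delta_{ij}\,t
\]
for all $i,j$ and all $t\in[0,T]$. By L\'evy's theorem, almost every Brownian path is rough.

\begin{thrm}\label{linstab}
Assume that $b_*\in\cB_M$ has the form
\begin{equation}\label{form}
b_*=v+\sum_j\xi_j\sigma_j,\qquad \xi\text{ rough},\quad v\in C([0,T];H^2),\quad v_t+v_{xxx}\in C([0,T];H^1).
\end{equation}
Then there are a bounded linear operator $\Phi:\cY\to\cH$ and a neighborhood $\mathcal N$ of $b_*$ in $\cB_M$ such that
\[
\|J_bw_0+A_b\Phi w_0\|\le4e^{-\bar aT}\|w_0\|\qquad\text{for all }b\in\mathcal N,\ w_0\in\cY .
\]
\end{thrm}

The proof rests on three propositions.

\subsection{Propagation of compactness and regularity}

\begin{prpstn}\label{compact}
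Let $b_n\to b$ in $\cB_M$. Let $w_n$ solve \eqref{lin} with coefficient $b_n$ and $F=0$. If $\|w_n(0)\|\le1$ and $w_n(0)\rightharpoonup0$ in $L^2(\T)$, then
\[
\limsup_{n\to\infty}\|w_n(T)\|\le e^{-\bar aT}.
\]
\end{prpstn}

\begin{proof}
The sequence $w_n$ is bounded in $L^\infty(0,T;L^2)$, and $\partial_tw_n$ is bounded in $L^\infty(0,T;H^{-3})$. Hence $w_n$ is relatively compact in $C([0,T];H^{-1})$. Every limit point solves \eqref{lin} with zero data, so $w_n\to0$ in that space.

Let $z_n$ be the primitive of $w_n-[w_n]$ with mean value zero. Then $[w_n]\to0$ uniformly, $z_n\to0$ in $C([0,T];L^2)$, and $r_n:=\partial_tz_n+\partial_x^3z_n$ is bounded in $L^\infty(0,T;L^2)$. Take $\psi\in C_0^\infty(\T\times(0,T))$. Multiplying by $2\psi z_n$, after a mollification in $x$, we get
\[
3\iint\psi_x(\partial_xz_n)^2=\iint(\psi_t+\psi_{xxx})z_n^2+2\iint\psi z_nr_n\longrightarrow0 .
\]
Thus $\iint\psi_xw_n^2\to0$. Since $w_n^2$ is bounded in $L^\infty(0,T;L^1)$, it follows by approximation in $L^1(0,T;L^\infty)$ that $\iint\theta\,w_n^2\to0$ for every continuous $\theta$ with $[\theta(\cdot,t)]=0$ for all $t$.

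By \eqref{energy},
\[
e^{2\bar aT}\|w_n(T)\|^2=\|w_n(0)\|^2-\iint e^{2\bar at}\big(\partial_xb_n+2(a-\bar a)\big)w_n^2 .
\]
The weight in the last integral converges uniformly to such a function $\theta$. The integral therefore tends to $0$.
\end{proof}

\begin{prpstn}\label{ucp}
Let $b\in\cB_M$, and let $\varphi\in L^\infty(0,T;L^2)$ solve \eqref{adj}. If $\varphi=0$ on $\omega_1\times(0,T)$ for some nonempty open interval $\omega_1$, then $\varphi\equiv0$.
\end{prpstn}

\begin{proof}
Choose a compact interval $\omega_2\subset\omega_1$ with nonempty interior, and $q\in C^\infty(\T)$ with $q'=1$ outside $\omega_2$. Suppose that $\varphi\in L^2_{loc}(0,T;H^k)$ for some $k\in\{0,1,2\}$. Set $z=\partial_x^k(\rho_\varepsilon*\varphi)$, where $\rho_\varepsilon$ is a compactly supported mollifier in $x$. Leibniz' rule and Friedrichs' lemma give
\[
z_t+z_{xxx}+bz_x=r,\qquad\|r(t)\|\le C\|\varphi(t)\|_k,
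\]
uniformly in $\varepsilon$. For $k=2$ this uses $\|b_{xx}\varphi_x\|\le C\|b\|_2\|\varphi\|_2$.

For small $\varepsilon$ we have $z=0$ on $\omega_2$. Multiplying by $2\psi(t)q(x)z$, with $0\le\psi\in C_0^\infty(0,T)$, we obtain
\[
3\iint\psi z_x^2=\iint\big(\psi'q+\psi q'''+\psi\,(qb)_x\big)z^2+2\iint\psi qzr\le C .
\]
Hence $\varphi\in L^2_{loc}(0,T;H^{k+1})$. Three such steps give $\varphi\in L^2_{loc}(0,T;H^3)$.

We now apply the theorem of Saut and Scheurer \cite{SS}: if a solution in $L^2_{loc}(H^3_{loc})$ of $\varphi_t+\varphi_{xxx}+r_1\varphi_x+r_0\varphi=0$, with bounded $r_0$ and $r_1$, vanishes on an open set, then it vanishes on every line $t=\text{const}$ that meets this set.
\end{proof}

\subsection{Approximate controllability along rough trajectories}

\begin{prpstn}\label{dense}
If $b_*$ satisfies \eqref{form}, then the range of $A_{b_*}$ is dense in $\cY$.
\end{prpstn}

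\begin{proof}
Let $\varphi_T\in\cY$ be orthogonal to the range. Let $\varphi$ solve \eqref{adj} with $b=b_*$ and $\varphi(T)=\varphi_T$. By \eqref{dual}, $(\varphi(t),\sigma_j)=0$ for all $t$ and $j$.

\medskip
\noindent{\sc Claim.} If $f\in C^\infty(\T)$ and $(\varphi(t),f)\equiv0$, then $(\varphi(t),(\sigma_jf)_x)\equiv0$ for every $j$.

\medskip
Differentiating $(\varphi,f)$ by means of \eqref{dual}, we find
\begin{equation}\label{X}
X_0(t)+\sum_{j=1}^mX_j(t)\xi_j(t)=0,
\end{equation}
where
\[
X_0=(\varphi,f'''+af)+(\varphi,(fv)_x),\qquad X_j=(\varphi,(\sigma_jf)_x).
\]
By \eqref{dual} again, the $X_j$ with $j\ge1$ and the first term of $X_0$ are Lipschitz in $t$. We show that $Y=(\varphi,(fv)_x)$ satisfies
\begin{equation}\label{holder}
\sup_t|Y(t+\tau)-Y(t)|=o(\sqrt\tau)\qquad\text{as }\tau\to0^+ .
\end{equation}

Let $\Pi_N$ be the projection on the frequencies $|k|\le N$. Set $v_N=\Pi_Nv$, $\psi_N=(fv_N)_x$ and $Y_N=(\varphi,\psi_N)$. Since $v\in C([0,T];H^2)$, the numbers $\varepsilon_N=\sup_t\|v-v_N\|_2$ tend to $0$, and $|Y-Y_N|\le C\varepsilon_N/N$. Moreover,
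\[
(\partial_t+\partial_x^3)\psi_N=\partial_x\big(f\,\Pi_N(v_t+v_{xxx})\big)+\partial_x\big([\partial_x^3,f]\,v_N\big).
\]
The commutator has order two, so the right-hand side has $L^2$ norm at most $C(1+\|v_N\|_3)\le CN$. Also $\|(b_*\psi_N)_x+a\psi_N\|\le C$. Thus $|Y_N'|\le CN$ by \eqref{dual}, and
\[
|Y(t+\tau)-Y(t)|\le C(\varepsilon_N/N+N\tau).
\]
Take $N=\lceil\theta\tau^{-1/2}\rceil$, let $\tau\to0$, and then let $\theta\to0$. This proves \eqref{holder}.

Now take increments of \eqref{X} along the $n$-th dyadic partition. Uniformly in $k$,
\[
\sum_{j=1}^mX_j(t_k)\big(\xi_j(t_{k+1})-\xi_j(t_k)\big)=o(2^{-n/2}).
\]
The sum over $k$ of the squares of these quantities therefore tends to $0$. Since $\xi$ is rough and the $X_j$ are continuous, it also tends to $\int_0^T\sum_{j\ge1}X_j^2\,dt$. The claim follows.

\medskip
By the claim, $\varphi(t)$ is orthogonal to $\cV$ for every $t$. In case (A), $\varphi$ vanishes on $\omega_0\times(0,T)$, and $\varphi_T=0$ by Proposition \ref{ucp}. In case (B), $\varphi=c(t)$ on $\omega_0\times(0,T)$, and \eqref{adj} gives $c'=ac$. Then $\varphi-c(t)$ also solves \eqref{adj}, and it vanishes identically by Proposition \ref{ucp}. So $\varphi_T$ is a constant with mean value zero.
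\end{proof}

\noindent{\bf Proof of Theorem \ref{linstab}:}
There are an integer $N$ and a neighborhood $\mathcal N$ of $b_*$ such that
\[
\|J_b(1-\Pi_N)\|_{\cY\to\cY}\le2e^{-\bar aT}\qquad\text{for all }b\in\mathcal N .
\]
Otherwise we could find $b_n\to b_*$ and unit vectors $w_n(0)$ with $\Pi_nw_n(0)=0$ that contradict Proposition \ref{compact}.

The space $\Pi_N\cY$ has finite dimension. By Proposition \ref{dense}, there is a linear map $\Phi=\Phi\Pi_N$ with $\|J_{b_*}\Pi_N+A_{b_*}\Phi\|\le e^{-\bar aT}$.

Fix $w_0\in\Pi_N\cY$. Let $w^b$ be the solution of \eqref{lin} with datum $w_0$ and control $h=\Phi w_0$. Then $w^{b_*}\in L^\infty(0,T;H^1)$. The difference $w^b-w^{b_*}$ solves \eqref{lin} with zero datum and $F=((b_*-b)w^{b_*})_x$, and $F\to0$ in $L^\infty(0,T;L^2)$ as $b\to b_*$. Hence $b\mapsto J_b\Pi_N+A_b\Phi$ is continuous at $b_*$ in operator norm. After shrinking $\mathcal N$, its norm is at most $2e^{-\bar aT}$ on $\mathcal N$. Adding the two bounds gives the theorem. \qed

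\section{Preliminaries}

The constants of this section depend only on $a$ and on the $\sigma_j$, unless stated otherwise.

\subsection{A Lyapunov functional}

Since $1-a/\bar a$ has mean value zero, there is $p\in C^\infty(\T)$ with
\[
\bar a\,p'=\bar a-a .
\]
With $I$ as in \eqref{integrals}, and a large constant $\Lambda$ to be chosen, define
\begin{gather*}
E(u)=1+\|u-2\bar ap\|^2,\qquad K(u)=\int_\T p\Big(u_x^2-\frac13u^3\Big)dx,\\
U=I+\frac{2\bar a}3K+\Lambda E^{7/3},\qquad V=U^{3/7}.
\end{gather*}
For a functional $\Psi$ and a smooth function $u$, let
\[
\mathcal D\Psi(u)=\Psi'(u)[-u_{xxx}-uu_x-au].
\]
This is the derivative of $\Psi$ along the damped flow without noise.

\begin{lmm}\label{lyap}
If $\Lambda$ is large enough, then $U\ge1$, $U$ is comparable to $1+\|u\|^{14/3}+\|u_{xx}\|^2$, and there are $c_0,C,C_1>0$ such that
\begin{equation}\label{DU}
\mathcal DU\le-c_0U+C,\qquad\|u_x\|_{L^\infty}\le C_1V(u).
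\end{equation}
Furthermore, for all smooth $u$ and $\sigma$,
\begin{equation}\label{Uder}
\begin{gathered}
|U'(u)[\sigma]|\le C\|\sigma\|_{C^4}U^{11/14},\qquad|U''(u)[\sigma,\sigma]|\le C\|\sigma\|_{C^4}^2U^{4/7},\\
|U'(u)[(\sigma u)_x]|\le C\|\sigma\|_{C^4}U .
\end{gathered}
\end{equation}
\end{lmm}

\begin{proof}
Integration by parts and the choice of $p$ give
\[
\mathcal DE=-2\int_\T au^2-2\bar a\int_\T p'u^2+O(\|u\|)=-2\bar a\|u\|^2+O(\|u\|).
\]
Since $E$ is comparable to $1+\|u\|^2$, we get $\mathcal DE\le-\bar aE+C$, and then
\begin{equation}\label{DE}
\mathcal D(E^{7/3})\le-\bar aE^{7/3}+C .
\end{equation}

We shall use the inequalities
\begin{equation}\label{GN}
\begin{gathered}
\|u_x\|^2\le\|u\|\|u_{xx}\|,\qquad\|u_x\|_{L^\infty}\le C\|u\|^{1/4}\|u_{xx}\|^{3/4},\\
\|u\|_{L^\infty}\le C\big(\|u\|+\|u\|^{3/4}\|u_{xx}\|^{1/4}\big).
\end{gathered}
\end{equation}
Call a term {\em negligible} if, for every $\varepsilon>0$, it is bounded by $\varepsilon\|u_{xx}\|^2+C_\varepsilon E^{7/3}$. By \eqref{GN} and Young's inequality,
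\[
\int_\T|u|u_x^2,\qquad\int_\T u^4,\qquad\int_\T u^2|u_{xx}|,\qquad\|u\|_1\|u_{xx}\|
\]
are negligible. For instance, the leading bounds for the first two are $\|u\|^{7/4}\|u_{xx}\|^{5/4}$ and $\|u\|^{7/2}\|u_{xx}\|^{1/2}$. The integrals of $u_x^2$, $|u|^3$ and $u^2|u_x|$ are negligible too. In particular, $I+\frac{2\bar a}3K$ equals $\|u_{xx}\|^2$ up to negligible terms. This gives the stated size of $U$ for large $\Lambda$.

The integral $I$ is conserved by \eqref{kdv}. Hence
\[
\mathcal DI=-I'(u)[au]=-2\int_\T au_{xx}^2+\text{negligible terms}.
\]
Put $Q=u_{xx}+u^2/2$. Along \eqref{kdv} one has $(u_x^2-u^3/3)_t=(Q^2-2u_xQ_x)_x$. Therefore
\begin{align*}
\mathcal DK&=-\int_\T p'(Q^2+2u_{xx}Q)-2\int_\T p''u_xQ-K'(u)[au]\\
&=-3\int_\T p'u_{xx}^2+\text{negligible terms}.
\end{align*}
The choice of $p$ now gives
\[
\mathcal D\Big(I+\frac{2\bar a}3K\Big)=-2\bar a\|u_{xx}\|^2+\text{negligible terms}\le-\bar a\|u_{xx}\|^2+CE^{7/3}.
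\]
Together with \eqref{DE}, this proves the first part of \eqref{DU} for large $\Lambda$.

Next, $\|u\|\le CU^{3/14}$ and $\|u_{xx}\|\le CU^{1/2}$. So \eqref{GN} yields
\[
\|u_x\|_{L^\infty}\le CU^{3/7},\qquad\|u\|_{L^\infty}\le CU^{2/7},\qquad\|u_x\|^2+\int_\T|u|^3\le CU^{5/7}.
\]
The first of these bounds is the second part of \eqref{DU}.

For \eqref{Uder}, assume $\|\sigma\|_{C^4}=1$. In the direction $\sigma$, the first derivatives of $I$ and $K$ are $O(1+\|u\|_1^2+\int|u|^3)=O(U^{5/7})$. Their second derivatives are $O(1+\|u_x\|+\|u\|^2)=O(U^{3/7})$. The corresponding derivatives of $E^{7/3}$ are $O(E^{11/6})=O(U^{11/14})$ and $O(E^{4/3})=O(U^{4/7})$. Finally, integration by parts gives
\[
I'(u)[\sigma u_x]=\int_\T\Big(3\sigma'u_{xx}^2+2\sigma''u_xu_{xx}-\frac53\sigma'uu_x^2-\frac5{36}\sigma'u^4\Big)=O(U).
\]
In the same way $I'(u)[\sigma'u]$ and $K'(u)[(\sigma u)_x]$ are $O(U)$, and $E'(u)[(\sigma u)_x]=O(E)$.
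\end{proof}

\subsection{Well-posedness and moment estimates}

We solve \eqref{sys} path by path. For $\xi\in\cC$, put $W=\sum_j\xi_j\sigma_j$. The function $u=v+W$ is called the solution with data $(u_0,\xi)$ if $v(0)=u_0$ and
\begin{equation}\label{veq}
v_t+v_{xxx}+vv_x+av=-(Wv)_x-WW_x-W_{xxx}-aW .
\end{equation}

\begin{prpstn}\label{wp}
Let $T>0$. For $(u_0,\xi)\in\cX\times\cC$ there is a unique solution $u\in C([0,T];\cX)$. It depends continuously on the data, and it is smooth in $x$ if $u_0$ is smooth. Moreover, the following hold.
\begin{itemize}
\item[(i)] On bounded subsets of $\cX\times\cC$, the solutions are bounded in $C([0,T];H^2)$, and any two of them satisfy
\[
\sup_t\|u'(t)-u(t)\|\le C\big(\|u_0'-u_0\|+|\xi'-\xi|_\infty\big),
\]
where $C$ depends on $T$ and on the subset.
\item[(ii)] There are $\delta_0,C>0$, independent of $T$, such that $|\xi|_\infty\le\delta_0$ implies $V(u(t))\le CV(u_0)$ on $[0,T]$.
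\item[(iii)] Two solutions with the same path $\xi$ satisfy
\[
\|u'(t)-u(t)\|\le\|u_0'-u_0\|\exp\Big(C_1\int_0^tV(u(\tau))\,d\tau\Big).
\]
\end{itemize}
\end{prpstn}

\begin{proof}
The coefficients of \eqref{veq} are smooth in $x$ and continuous in $t$. Local well-posedness in $H^2$ and persistence of regularity thus follow from the classical energy method of Bona and Smith \cite{BS}; see also \cite{GMR}. For smooth solutions, \eqref{DU} and \eqref{Uder} give
\[
\frac d{dt}U(v)\le\big(-c_0+C|\xi(t)|+C|\xi(t)|^2\big)U(v)+C .
\]
Integrating, and approximating $H^2$ data by smooth data, we obtain global existence, the bound in (i), and (ii).

Let $w=u'-u$, $b=(u+u')/2$ and $Z=W'-W$. Then $w-Z$ solves \eqref{lin} with $F=-Z_{xxx}-(bZ)_x-aZ$, which gives the Lipschitz estimate in (i). If $Z=0$, then $\int b_xw^2=\int u_xw^2$ because $b=u+w/2$. So (iii) follows from \eqref{energy} and \eqref{DU}.
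\end{proof}

Taking $\xi=\beta=(\beta_1,\dots,\beta_m)$ produces a Markov process on $\cX$. We denote its transition probabilities by $P_t(u_0,\cdot)$.

\begin{prpstn}\label{moments}
There are $c,\eta_0,C>0$ such that, for $0<\eta\le\eta_0$, $t\ge0$ and $u_0\in\cX$,
\begin{align}
\E\exp\Big(\eta c\int_0^tV(u(\tau))\,d\tau\Big)&\le\exp\big(\eta\,(V(u_0)+Ct)\big),\label{m1}\\
\E\exp\big(\eta V(u(t))\big)&\le\exp\big(\eta\,(e^{-ct}V(u_0)+C)\big).\label{m2}
\end{align}
\end{prpstn}

\begin{proof}
By Fatou's lemma we may assume that $u_0$ is smooth. It\^o's formula and Lemma \ref{lyap} show that the drift of $U(u(t))$ is at most $-\frac{c_0}2U+C$, and that its diffusion coefficients are $O(U^{11/14})$. The function $U\mapsto U^{3/7}$ is increasing and concave, and $\frac{11}{14}-\frac47=\frac3{14}$. Hence, for some $c,C_0>0$ and some continuous local martingale $L$,
\[
dV\le(-2cV+C)\,dt+dL,\qquad d\langle L\rangle\le C_0V\,dt .
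\]
It follows that
\begin{align*}
c\int_0^tV\,d\tau&\le V(u_0)+Ct+L(t)-c\int_0^tV\,d\tau,\\
V(u(t))&\le e^{-ct}V(u_0)+\frac Cc+\int_0^te^{c(\tau-t)}dL(\tau)-c\int_0^te^{c(\tau-t)}V\,d\tau .
\end{align*}
Let $\eta_0=2c/C_0$. In each line, multiplied by $\eta\le\eta_0$, the last two terms are bounded by $\tilde L(t)-\frac12\langle\tilde L\rangle(t)$ for a continuous local martingale $\tilde L$ on $[0,t]$ with $\tilde L(0)=0$. The exponential of this expression has expectation at most $1$.
\end{proof}

By Jensen's inequality, \eqref{m2} implies
\begin{equation}\label{m3}
\E V(u(t))\le e^{-ct}V(u_0)+K_0
\end{equation}
for some constant $K_0\ge1$.

\begin{lmm}\label{rest}
If $\xi=0$, then $\|u(t)\|\to0$ as $t\to\infty$, uniformly for $u_0$ in a bounded subset of $\cX$.
\end{lmm}

\begin{proof}
We have $\frac d{dt}\|u\|^2=-2\int au^2$. If the statement fails, there are solutions $u_n$ with bounded data and $\|u_n(n)\|\ge\delta>0$. Choose a unit time interval in $[0,n]$ on which $\iint au_n^2\le C/n$, and translate it to $[0,1]$. By Proposition \ref{wp}(ii), the translated solutions are bounded in $C([0,1];H^2)$. A subsequence thus converges in $C([0,1];L^2)$ to a solution $u\in L^\infty(0,1;H^2)$ with $au=0$ and $\|u(t)\|\ge\delta$. But $\varphi=u$ solves \eqref{adj} with $b=u$, and it vanishes where $a>0$. Proposition \ref{ucp} gives $u=0$, a contradiction.
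\end{proof}

\section{Nonlinear systems}

Throughout this section, $u$ and $u'$ are the solutions issued from $u_0$ and $u_0'$, and $w_0=u_0'-u_0$. We write $B_R$ for the closed ball of radius $R$ in $\cX$. It is compact for the $L^2$ distance.

\subsection{From control to coupling}

\begin{prpstn}\label{coupling}
Let $T,R,\delta>0$ be given. There exist $\rho\in(0,1]$ and $C_*>0$ with the following property. If $u_0,u_0'\in B_R$ and $\|w_0\|\le\rho$, then one can construct standard $\R^m$-valued Brownian motions $\beta$ and $\beta'$ on $[0,T]$, driving $u$ and $u'$, and a partition of the probability space into three events, such that
\begin{itemize}
\item[(i)] $\|u'(T)-u(T)\|\le4e^{-\bar aT}\|w_0\|$ on $\Omega_1$;
\item[(ii)] $\beta'=\beta$ on $\Omega_2$, and $\Pb(\Omega_2)\le\delta$;
\item[(iii)] $\Pb(\Omega_3)\le C_*\|w_0\|$.
\end{itemize}
\end{prpstn}

\begin{proof}
{\sc Step 1.} Fix $u_*\in B_R$ and a rough path $\xi_*$. We claim that there are $r>0$ and a bounded linear operator $\Phi:\cY\to\cH$ such that the solutions with data $(u_0,\xi)$ and $(u_0',\xi+\Phi w_0)$ satisfy the inequality in (i) whenever
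\[
u_0,u_0'\in B_R,\qquad\|u_0-u_*\|\le r,\quad\|u_0'-u_*\|\le r,\qquad|\xi-\xi_*|_\infty\le r .
\]

Let $M$ be a bound in $C([0,T];H^2)$ for all solutions whose initial state lies in $B_R$ and whose path is within distance $2$ of $\xi_*$. Let $b_*$ be the solution with data $(u_*,\xi_*)$. It satisfies \eqref{form}, since $v_t+v_{xxx}=-(b_*\partial_xb_*+ab_*+W_{xxx})$ belongs to $C([0,T];H^1)$. Take $\Phi$ and $\mathcal N$ from Theorem \ref{linstab}.

The difference $u'-u$ solves the linear system \eqref{lin} exactly, with $b=(u+u')/2$ and control $h=\Phi w_0$. If $r$ is small, then $b\in\mathcal N$ by Proposition \ref{wp}(i). This proves the claim.

\medskip
\noindent{\sc Step 2.} Let $\mathcal W$ be the Wiener measure on $\cC$. Choose a compact set $\mathcal K$ of rough paths with $\mathcal W(\mathcal K)\ge1-\delta$. Keeping $u_*$ fixed, select $\xi^1,\dots,\xi^n\in\mathcal K$, with radii $r_i$ and operators $\Phi_i$ given by Step 1, so that the balls $B(\xi^i,r_i/2)$ cover $\mathcal K$. Set
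\[
g_i(\xi)=\Big(1-\frac{|\xi-\xi^i|_\infty}{r_i}\Big)_+,\qquad
\chi_i=\frac{g_i}{\max\{\frac12,\sum_lg_l\}},\qquad\chi_0=1-\sum_{i=1}^n\chi_i .
\]
These functions are Lipschitz on $\cC$ with values in $[0,1]$, and $\chi_0=0$ on $\mathcal K$.

Put $r(u_*)=\min_ir_i$. Finitely many $L^2$ balls with centers $u_*$ and radii $r(u_*)/2$ cover $B_R$. Choose $\rho\le1$ smaller than all these radii, and so small that $\rho\|\Phi_i\|\le1$ for each of the finitely many operators involved.

\medskip
\noindent{\sc Step 3.} Given $u_0$ and $u_0'$, pick one of these balls that contains $u_0$. Put $h_0=0$ and $h_i=\Phi_iw_0$ for $i\ge1$. Draw $\beta$ with law $\mathcal W$, then draw an index $\iota\in\{0,\dots,n\}$ with conditional probabilities $\chi_i(\beta)$. Set $\tilde\beta=\beta+h_\iota$.

The shifts $h_i$ are deterministic. By the Cameron-Martin theorem, the law of $\tilde\beta$ has the density
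\[
\sum_{i=0}^n\chi_i(\cdot-h_i)\,D_{h_i}
\]
with respect to $\mathcal W$, where $D_h$ is the density of the law of $\beta+h$. For $\|h\|_\cH\le1$ one has
\[
\|D_h-1\|_{L^1(\mathcal W)}\le\big(e^{\|h\|_\cH^2}-1\big)^{1/2}\le2\|h\|_\cH .
\]
Since $\sum_i\chi_i=1$, the total variation distance between the law of $\tilde\beta$ and $\mathcal W$ is at most
\[
\sum_{i=1}^n\big(\mathrm{Lip}(\chi_i)\,|h_i|_\infty+2\|h_i\|_\cH\big)\le C_*\|w_0\| .
\]
After enlarging the probability space, a maximal coupling provides $\beta'$ with law $\mathcal W$ and $\Pb(\beta'\ne\tilde\beta)\le C_*\|w_0\|$. The events
\[
\Omega_1=\{\beta'=\tilde\beta,\ \iota\ge1\},\qquad\Omega_2=\{\beta'=\tilde\beta,\ \iota=0\},\qquad\Omega_3=\{\beta'\ne\tilde\beta\}
\]
have the required properties.
\end{proof}

\subsection{Exponential mixing}

Fix $s\in[0,2)$. Let $\eta=\eta_0/4$, and choose $\alpha>0$ with
\[
\alpha\le\min\{1,2-s\},\qquad4\alpha C_1\le c\eta .
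\]
For $A\ge1$ define
\[
d(u,u')=\min\Big\{1,\ A\,\|u'-u\|^\alpha\,e^{\eta(V(u)+V(u'))}\Big\}.
\]
For a continuous function $k\ge0$ on $\cX\times\cX$, let $\mathsf W^t_k(u_0,u_0')$ be the infimum of $\E\,k(u(t),u'(t))$ over all couplings of $P_t(u_0,\cdot)$ and $P_t(u_0',\cdot)$. Optimal couplings exist and can be chosen measurably in $(u_0,u_0')$ \cite[Corollary 5.22]{Villani}. They can therefore be composed by means of the Markov property.

\begin{prpstn}\label{contract}
There exist $T>0$ and $A\ge1$ such that $e^{-cT}\le\frac14$ and
\[
\mathsf W_d^T(u_0,u_0')\le\tfrac12\,d(u_0,u_0')\qquad\text{whenever }d(u_0,u_0')<1 .
\]
\end{prpstn}

\begin{proof}
Write
\[
S=V(u_0)+V(u_0'),\qquad\Gamma=\exp\Big(\alpha C_1\int_0^TV(u)\,dt\Big),\qquad\Theta=e^{\eta(V(u(T))+V(u'(T)))} .
\]
Suppose that $e^{-cT}\le\frac14$. By \eqref{m1} and \eqref{m2}, in $L^4(\Omega)$ we have
\[
\|\Gamma\|_{L^4}\le e^{\eta(V(u_0)+CT)/4},\qquad\|e^{\eta V(u(T))}\|_{L^4}\le Ce^{\eta V(u_0)/4},
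\]
and similarly for $u'$. By H\"older's inequality there is $C_2$, independent of $T$, such that for every coupling of the two Brownian motions
\begin{equation}\label{H}
\|\Theta\|_{L^2}\le C_2\,e^{\eta S/4},\qquad\|\Gamma\Theta\|_{L^{4/3}}\le C_2\,e^{C_2T}e^{\eta S/2}.
\end{equation}

Choose first $T$, with $e^{-cT}\le\frac14$, and then $S_0$ and $\delta$, so that
\[
C_2\big(4e^{-\bar aT}\big)^\alpha\le\tfrac18,\qquad C_2\,e^{C_2T}e^{-\eta S_0/2}\le\tfrac12,\qquad C_2\,e^{C_2T}\delta^{1/4}\le\tfrac18 .
\]
Take $R$ with $\{V\le S_0\}\subset B_R$. Let $\rho$ and $C_*$ be given by Proposition \ref{coupling} for these $T,R,\delta$. Finally, set $A=\max\{\rho^{-\alpha},4C_*\}$.

Assume that $d(u_0,u_0')<1$. Then $d(u_0,u_0')=A\|w_0\|^\alpha e^{\eta S}$ and $\|w_0\|\le\rho$. We distinguish two cases.

\medskip
\noindent\underline{(i) $S\ge S_0$.} Drive both solutions by the same Brownian motion. Proposition \ref{wp}(iii) and \eqref{H} give
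\[
\E\,d(u(T),u'(T))\le A\|w_0\|^\alpha\,\E(\Gamma\Theta)\le\tfrac12A\|w_0\|^\alpha e^{\eta S}.
\]

\noindent\underline{(ii) $S<S_0$.} Use the coupling of Proposition \ref{coupling}. On $\Omega_2$ we apply Proposition \ref{wp}(iii), and on $\Omega_3$ we use $d\le1$. This gives
\begin{align*}
\E\,d(u(T),u'(T))&\le A\|w_0\|^\alpha\Big(\big(4e^{-\bar aT}\big)^\alpha\,\E\Theta+\delta^{1/4}\|\Gamma\Theta\|_{L^{4/3}}\Big)+C_*\|w_0\|\\
&\le\Big(\frac18+\frac18+\frac14\Big)A\|w_0\|^\alpha e^{\eta S}.\qedhere
\end{align*}
\end{proof}

From now on $T$ and $A$ are fixed. Since $d\le1$, we have $\mathsf W_d^T\le d$ for all pairs. Composing couplings, we obtain
\begin{equation}\label{iter}
\mathsf W_d^{nT}(u_0,u_0')\le\tfrac12\,d(u_0,u_0')\qquad\text{if }n\ge1\text{ and }d(u_0,u_0')<1 .
\end{equation}

\begin{prpstn}\label{small}
There exist $n\ge1$ and $\varepsilon_0\in(0,1)$ such that $\mathsf W_d^{nT}(u_0,u_0')\le1-\varepsilon_0$ whenever $V(u_0)+V(u_0')\le8K_0$.
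\end{prpstn}

\begin{proof}
Drive both solutions by the same path $\xi$. If $|\xi|\le\delta_0$ on $[0,nT]$, Proposition \ref{wp}(ii) bounds $V(u(nT))+V(u'(nT))$ by a constant independent of $n$. So there is $\epsilon>0$, independent of $n$, such that $d(u(nT),u'(nT))\le\frac12$ as soon as $\|u(nT)\|$ and $\|u'(nT)\|$ are at most $2\epsilon$.

By Lemma \ref{rest}, choose $n$ so that these two norms are at most $\epsilon$ when $\xi=0$. By Proposition \ref{wp}(i), there is $\delta_1\in(0,\delta_0]$ such that they are at most $2\epsilon$ when $|\xi|\le\delta_1$ on $[0,nT]$. Both choices are uniform over the data considered. The event $\{|\beta|\le\delta_1\text{ on }[0,nT]\}$ has positive probability, which we call $2\varepsilon_0$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main3}:}
We first run the argument of the weak Harris theorem of \cite{HMS}. Let $t_*=nT$, with $n$ as in Proposition \ref{small}. Set
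\[
\gamma=\frac{\varepsilon_0}{12K_0},\qquad\tilde d(u,u')=\Big(d(u,u')\,\big(1+\gamma V(u)+\gamma V(u')\big)\Big)^{1/2}.
\]
With $S=V(u_0)+V(u_0')$, the Cauchy-Schwarz inequality and \eqref{m3} give, at the pair $(u_0,u_0')$,
\[
\big(\mathsf W_{\tilde d}^{t_*}\big)^2\le\mathsf W_d^{t_*}\cdot\Big(1+\frac\gamma2S+2\gamma K_0\Big).
\]
We bound the right-hand side in three cases.
\begin{itemize}
\item If $d<1$, it is at most $\frac12(1+2\gamma K_0)\,\tilde d^{\,2}\le\frac34\,\tilde d^{\,2}$, by \eqref{iter}.
\item If $d=1$ and $S\ge8K_0$, it is at most $1+\frac34\gamma S\le\frac{1+6\gamma K_0}{1+8\gamma K_0}\,\tilde d^{\,2}$.
\item If $d=1$ and $S\le8K_0$, it is at most $(1-\varepsilon_0)(1+6\gamma K_0)\le(1-\frac{\varepsilon_0}2)\,\tilde d^{\,2}$, by Proposition \ref{small}.
\end{itemize}
Hence there is $\theta<1$ such that
\begin{equation}\label{gap}
\mathsf W_{\tilde d}^{kt_*}\le\theta^k\,\tilde d\qquad\text{for all }k\ge0 .
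\end{equation}

Next we construct an invariant measure. By \eqref{m3}, the averages $t^{-1}\int_0^tP_\tau(0,\cdot)\,d\tau$ are tight on $L^2(\T)$. Let $\mu$ be a weak limit point as $t\to\infty$. By lower semicontinuity, $\mu$ is concentrated on $\cX$ and $\int V\,d\mu<\infty$. By Proposition \ref{wp}(iii), the semigroup preserves the bounded functions on $\cX$ that are continuous for the $L^2$ distance. The Krylov-Bogolyubov argument then shows that $\mu$ is invariant.

Now let $f$ be as in \eqref{mix}. If $d(u,u')<1$, then $\|u-u'\|\le1$. Since $\alpha\le2-s$, we get
\[
\|u-u'\|_s\le C\|u-u'\|^{1-s/2}\|u-u'\|_2^{s/2}\le C\|u-u'\|^{\alpha/2}e^{\eta(V(u)+V(u'))/2}.
\]
Thus $|f(u)-f(u')|\le C\tilde d(u,u')$ for all pairs. Integrating \eqref{gap} with respect to $\mu(du_0')$ gives
\[
\Big|P_{kt_*}f(u_0)-\int f\,d\mu\Big|\le C\theta^k\,V(u_0)^{1/2}.
\]
For $t=kt_*+\tau$ with $0\le\tau<t_*$, apply $P_\tau$ and use \eqref{m3}. Since $V(u_0)^{1/2}\le C(1+\|u_0\|_2)$, we obtain \eqref{mix}.

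Finally, let $\mu'$ be any invariant probability measure on $\cX$. By dominated convergence, $\int f\,d\mu'=\int P_tf\,d\mu'\to\int f\,d\mu$ for every such $f$. These functions determine Borel measures on $\cX$, so $\mu'=\mu$. In particular $\mu$ does not depend on $s$. \qed

\section{Degenerate and localized noises}

It remains to check the hypotheses of Theorem \ref{main3} in the two cases announced.

\medskip
\noindent{\bf Proof of Theorem \ref{main2}:}
The complexification of $\cV$ contains $e^{\pm ix}$ and is stable under $f\mapsto(e^{\pm ix}f)_x$. By induction it contains $e^{ikx}$ for every $k\ne0$. A function orthogonal to $\cV$ is therefore constant, and (B) holds. \qed

\medskip
With a single profile $\sigma$, the space $\cV$ is spanned by the functions $f_0=\sigma$, $f_{k+1}=(\sigma f_k)_x$. It is unchanged when $\sigma$ is multiplied by $\nu\ne0$. Theorem \ref{main1} thus follows from Theorem \ref{main3} and the next result.

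\begin{prpstn}\label{profile}
Let $\omega\subset\T$ be open and nonempty. There exist an open interval $\omega_0\ne\emptyset$ and $\sigma\in C_0^\infty(\omega)$ such that every $\varphi\in L^2(\T)$ orthogonal to all the $f_k$ vanishes on $\omega_0$.
\end{prpstn}

\begin{proof}
We construct $\sigma$ in a coordinate $y\in\R$ in which $\sigma\partial_x=\partial_y$. Write $\langle y\rangle=(1+y^2)^{1/2}$, and set
\[
F(y)=\int_0^1(1+y^2)^{-1-r}\,r^3\,dr .
\]
This even function has the following properties.
\begin{itemize}
\item[(a)] $F(y)$ is comparable to $\langle y\rangle^{-2}(1+\log\langle y\rangle)^{-4}$, and $|F^{(k)}|\le C_k\langle y\rangle^{-k}F$ for all $k$.
\item[(b)] $F$ extends holomorphically to the strip $|\mathrm{Im}\,y|<\frac12$, where $|F(y)|\le C\langle\mathrm{Re}\,y\rangle^{-2}$.
\item[(c)] $\widehat F$ is positive on $\R$ and smooth away from the origin.
\end{itemize}
Properties (a) and (b) are read off the formula. The smoothness in (c) follows from (a). The positivity holds because $F$ is a mixture of Gaussians: for $q>0$, the function $(1+y^2)^{-q}$ is a positive multiple of $\int_0^\infty e^{-\lambda(1+y^2)}\lambda^{q-1}\,d\lambda$.

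By (a), $\sqrt F$ is integrable. Choose $x_0\in\omega$ and $\ell>0$ so small that
\[
x(y)=x_0+\ell\int_0^y\sqrt{F(y')}\,dy'
\]
is a diffeomorphism from $\R$ onto an interval $\omega_0$ of length less than $2\pi$ whose closure lies in $\omega$. Define $\sigma(x(y))=\ell\sqrt{F(y)}$ on $\omega_0$, and $\sigma=0$ elsewhere. On $\omega_0$ we have $\partial_x=(\ell\sqrt F)^{-1}\partial_y$, so (a) gives
\[
|\partial_x^k\sigma|\le C_k\sqrt F\,\big(\langle y\rangle\sqrt F\big)^{-k}\le C_k\langle y\rangle^{-1}(1+\log\langle y\rangle)^{2k-2}.
\]
The right-hand side tends to $0$ as $|y|\to\infty$. Hence $\sigma\in C_0^\infty(\omega)$.

Let $\varphi\in L^2(\T)$ be orthogonal to all the $f_k$, and put $\phi(y)=\varphi(x(y))$. Then $\int\phi^2\sqrt F\,dy<\infty$. By (a) and the Cauchy-Schwarz inequality, $\int|\phi|\langle y\rangle^{-2}dy<\infty$. Since $\sigma f_k=(\sigma\partial_x)^k\sigma^2=\ell^2F^{(k)}$ and $dx=\sigma\,dy$, the assumption reads
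\[
\int_\R\phi(y)F^{(k)}(y)\,dy=0\qquad\text{for all }k\ge0 .
\]
By (b), the function $t\mapsto\int\phi(y)F(y+t)\,dy$ is holomorphic in a strip around $\R$. All its derivatives vanish at $0$, so it vanishes identically.

Let $\psi$ be a Schwartz function with $\widehat\psi\in C_0^\infty(\R\setminus\{0\})$. By (c), $\psi=F*\psi_1$ for some Schwartz function $\psi_1$, and Fubini's theorem gives $\int\phi\psi=0$. Thus $\widehat\phi$ is supported at the origin, and $\phi$ is a polynomial. The condition $\int\phi^2\sqrt F<\infty$ forces $\phi$ to be constant, and $\int\phi F=0$ forces this constant to be zero.
\end{proof}

\end{document}
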